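\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}

\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\dd}{{\rm d}}
\newcommand{\Int}{{\rm int}\,}

\title[]{Self-dual Einstein metrics on open four manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every connected, non-compact, oriented topological four manifold is homeomorphic to a complete self-dual Einstein manifold of negative scalar curvature and bounded curvature. The metrics are limits of conformally compact ones, obtained by attaching thickened arcs, surfaces and $3$-manifolds along the conformal boundary.
\end{abstract}

\maketitle

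\section*{Introduction}

Which open $4$-manifolds carry a complete self-dual Einstein metric? The purpose of this paper is to answer this question in the topological category.

The following facts describe the background.

\begin{enumerate}
\item[(i)] A complete self-dual Einstein manifold of positive scalar curvature is $S^4$ or ${\mathbb C}P^2$ \cite{Hi,FK}. If the scalar curvature is zero, the metric is locally hyperk\"ahler, so that the universal cover is spin.
\smallskip

\item[(ii)] For negative scalar curvature, all known examples of finite volume are quotients of real or complex hyperbolic space, see \cite[Sec.~14]{Ye}.
\smallskip

\item[(iii)] There are many other complete examples of negative scalar curvature. They include the metrics of Pedersen and LeBrun on the ball and on disc bundles \cite{Pe,Le}, which belong to the Hermitian class determined by Apostolov and Gauduchon \cite{AG}; Biquard's families on the ball \cite{Bi}; and the toric metrics of Calderbank and Singer on finite or infinite chains of spheres \cite{CS}.
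\end{enumerate}

The manifolds in (iii) have very special topology, which reflects the fact that the metrics either have symmetries or are deformations of symmetric ones. We show that the equations themselves impose no such restriction: {\it every connected, non-compact, oriented topological $4$-manifold has a smooth structure for which it carries a complete self-dual Einstein metric of negative scalar curvature} (Theorem \ref{main}). This applies, for instance, to $S^3\times\R$, and to the complement of a point in any closed oriented $4$-manifold, with either orientation. The sectional curvature of our metrics is bounded by a universal constant. The smooth structure comes out of the construction and we are not able to prescribe it. The case of finite volume is left open.

Two earlier theorems served as a guide. Taubes \cite{Ta} proved that every closed oriented $4$-manifold acquires a self-dual {\it conformal} structure after connected sum with sufficiently many copies of ${\mathbb C}P^2$. Gompf \cite{Go} proved that an open oriented $4$-manifold is homeomorphic to a Stein surface precisely when it can be built from handles of index at most two; from his work we take the idea of correcting framings at the expense of the smooth structure. In Theorem \ref{main} there is no stabilization and no restriction on handles.

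On the analytic side, the closest results are those of Mazzeo--Pacard \cite{MP} and Biquard--Rollin \cite{BR}, who attach $1$-handles at the infinity of an Einstein manifold. Their constructions solve the Einstein equation without imposing self-duality.

\smallskip

The proof occupies five sections.

\smallskip

Section 1 describes self-dual Einstein metrics by ${\rm SO}(3)$-connections, following Pleba\'nski \cite{Pl}, Capovilla--Jacobson--Dell \cite{CJD} and Fine \cite{Fi}. Conformally compact metrics correspond to connections with a pole, as in \cite{FHKS}; a gauge-theoretic treatment of the Einstein boundary problem has also been announced by Fine, Mazzeo and Singer. What we need is that the equation is regular up to the boundary.

\smallskip

In Section 2 we prove that an approximate solution is close to an exact one, provided that, in a suitable conformal scale, every point lies at a bounded distance from the boundary (Theorem \ref{deform}). The error only has to be small pointwise. We let the conformal infinity vary and use unique continuation to remove the obstructions, a principle familiar from Anderson's work \cite{An}.

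\smallskip

In Section 3 we attach thickened surfaces along knots. The local models are Hermitian metrics from \cite{AG}, with a slowly varying parameter. Together with Freedman's theorems, this gives a topological substitute for a $2$-handle with any framing (Proposition \ref{fake}).

\smallskip

In Section 4 we find a substitute for a $3$-handle (Proposition \ref{page}). It is a thickened, almost hyperbolic $3$-manifold, built from a fine circle packing as in \cite{FPS}, and arranged so that it embeds in the handle it replaces.

\smallskip

Both substitutes create unwanted topology. Section 5 shows that it can be pushed off to infinity.

\section{Self-dual Einstein metrics and connections with a pole}

\subsection{The connection formalism}

All $4$-manifolds are oriented, and {\it self-dual} means $W^-=0$. If $E$ is an oriented Euclidean bundle of rank three, we identify $\mathfrak{so}(E)$ with $E$ by the cross product. In an oriented orthonormal frame, the curvature of a metric connection then reads $F^i=\dd A^i+\frac12\epsilon_{ijk}A^j\wedge A^k$.

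For $E=\La^-M$ we denote by $\om$ the tautological $E$-valued $2$-form, normalized so that its components $\om^i$ are orthogonal with $|\om^i|^2=2$. We use the following result, see \cite[Sec.~2]{Fi}.

\begin{prop}\label{pleb}{\rm (\cite{Pl,CJD})}
Suppose that a metric connection on $E$ satisfies $F^i\wedge F^j=-2\delta^{ij}v$ for a positive volume form $v$. Then the metric of volume form $v$ for which the $F^i$ are anti-self-dual is self-dual and Einstein, of scalar curvature $s=\pm12$. Conversely, if $g$ is self-dual and Einstein with $s=-12$, then the Levi-Civita connection of $\La^-M$, suitably oriented, has curvature $\om$.
\end{prop}

The normalization can be read off from the example $A^i=\dd x^i/y$, which gives the hyperbolic metric of the upper half-space.

\subsection{The equation up to the boundary}

A {\it pair} on a $4$-manifold $M$ with boundary consists of a metric $\bar g$ and a function $\rho$, both smooth up to the boundary, where $\rho$ is positive in the interior and vanishes to first order on $\partial M$. The pair is a {\it solution} if $g=\rho^{-2}\bar g$ is self-dual and Einstein with $s=-12$. If moreover $M$ is compact, we call $g$ a {\it conformally compact solution}; it is complete on $\Int M$. The scalar curvature of $\rho^{-2}\bar g$ tends to $-12|\dd\rho|^2_{\bar g}$ at the boundary, so a solution has $|\dd\rho|_{\bar g}=1$ there.

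Let $(\bar g,\rho)$ be any pair. Let $E=\La^-M$, $\om$ and the Levi-Civita connection $\bar A$ on $E$ be those of $\bar g$. By the conformal change formula, the Levi-Civita connection of $g$ induces $\bar A+\rho^{-1}e$ on $E$, where the $E$-valued $1$-form $e$ is linear in $\dd\rho$. For an $E$-valued $1$-form $a$ on $M$, put $b=e+a$ and let $F_a$ be the curvature of $\bar A+\rho^{-1}b$. Then
\begin{equation}\label{Omega}
\Om(a):=\rho^2F_a=\Xi+\rho\,\Theta,
\end{equation}
where
$$\Xi^i=-\dd\rho\wedge b^i+\tfrac12\epsilon_{ijk}b^j\wedge b^k,\qquad \Theta=\dd_{\bar A}b+\rho F_{\bar A}.$$

For $E$-valued $2$-forms $\phi,\psi$, let $\phi\cdot\psi$ be the symmetric trace-free part of the matrix $\phi^i\wedge\psi^j$, divided by the volume form of $\bar g$. It is a section of $S^2_0E$. Since
$$\Xi^i\wedge\Xi^j=-2\delta^{ij}\,\dd\rho\wedge b^1\wedge b^2\wedge b^3,$$
we have $\Xi\cdot\Xi=0$ for {\it every} $b$. Therefore
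\begin{equation}\label{S}
\Om(a)\cdot\Om(a)=\rho\,S(a),\qquad S(a):=2\,\Xi\cdot\Theta+\rho\,\Theta\cdot\Theta.
\end{equation}
Both $\Om(a)$ and $S(a)$ are polynomials in $a$ and its first covariant derivative, with coefficients depending smoothly on the $2$-jet of $(\bar g,\rho)$. No negative power of $\rho$ occurs.

\begin{Lemma}\label{equation}
{\rm (i)} If $(\bar g,\rho)$ is a solution, then $\Om(0)=\om$ and $S(0)=0$.

{\rm (ii)} Let $M$ be compact. If $a$ is smooth, $S(a)=0$, and $\Om(a)$ is close enough to $\om$, then $\Om(a)$ determines a smooth metric $\bar g'$ on $M$ such that $(\bar g',\rho)$ is a solution. Pointwise, $\bar g'$ is a smooth function of $\Om(a)$, equal to $\bar g$ when $\Om(a)=\om$.

{\rm (iii)} The derivative of $S$ at $0$ is
$$a\longmapsto La+2(\Om(0)-\om)\cdot\dd_{\bar A}a,\qquad L=D+B,$$
where $Da=2\,\om\cdot\dd_{\bar A}a$ and $B$ has order zero. The principal symbol of $DD^*$ is a positive constant times $|\xi|^2\,{\rm Id}$.
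\end{Lemma}

\begin{proof}
(i) holds in the interior by Proposition \ref{pleb}, hence everywhere by continuity.

For (ii), the forms $\Om^i(a)$ satisfy $\Om^i\wedge\Om^j=-2\delta^{ij}v$ with $v>0$ on all of $M$. Let $\bar g'$ be the metric of volume form $v$ making them anti-self-dual. Proposition \ref{pleb} applies to $\rho^{-2}\bar g'$, and the scalar curvature is negative because of its limit at the boundary.

The formula in (iii) follows from (\ref{Omega}) and (\ref{S}). Up to a constant, the symbol of $D^*$ sends $\psi$ to the $1$-forms $*(\xi\wedge\sum_i\psi_{ij}\om^i)$. The last claim follows since $|\xi\wedge\phi|^2=\frac12|\xi|^2|\phi|^2$ for every anti-self-dual form $\phi$.
\end{proof}

\subsection{The local models}\label{models}

Let $S^n_+$ be the closed unit hemisphere and $z$ its height function. Write the upper half-space as $\R^d\times\R^{3-d}\times[0,\infty)$, and divide the Euclidean metric by the squared distance to $\R^d$. This shows that, for $d=0,1,2$,
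\begin{equation}\label{hyp}
(H^{d+1}\times S^{3-d}_+,\ \rho=z)
\end{equation}
is a solution, namely real hyperbolic space. Here $H^1=\R$.

For $d=1$ this solution belongs to a family. Let $\kappa\in[-1,0]$, let $g_\Sigma$ be a metric of constant curvature $\kappa$ on a surface, with area form $v_\Sigma$, and let $\dd\varphi+\alpha$ be a connection form on a plane bundle over it. Put
\begin{equation}\label{herm}
\bar g=p\,g_\Sigma+\frac pq\,\dd z^2+\frac qp\,(\dd\varphi+\alpha)^2,\qquad \rho=z\in[0,1],
\end{equation}
where
$$p=1+(1+\kappa)(1-z),\qquad q=(1-z)\big(2+\kappa(1-z)\big).$$
With $1-z=\ell^2/2$, the metric on a fibre reads $P\,\dd\ell^2+P^{-1}\ell^2\dd\varphi^2$, where $P$ is a smooth positive function of $\ell^2$ and $\kappa$, equal to $1$ at $\ell=0$. Thus (\ref{herm}) is smooth on a disc bundle, with centre $z=1$. For $\kappa=-1$ the fibre is $S^2_+$.

If $\dd\alpha=\pm(1+\kappa)v_\Sigma$, then (\ref{herm}) is a solution for one of the two orientations, and changing the sign changes this orientation. Indeed, recall Tod's Ansatz \cite{To}, in the form used in \cite[Sec.~2.1]{AG}: the metric
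$$z^{-2}\big[we^u(\dd x^2+\dd y^2)+w\,\dd z^2+w^{-1}\vartheta^2\big]$$
is self-dual Einstein with $s=-12$, for a suitable orientation, when
$$u_{xx}+u_{yy}+(e^u)_{zz}=0,\qquad w=1-\tfrac12zu_z,$$
and, if $w$ only depends on $z$, $\dd\vartheta=-(we^u)_z\,\dd x\wedge\dd y$. For $e^u(\dd x^2+\dd y^2)=q\,g_\Sigma$ these conditions follow from
$$q''=2\kappa,\qquad q-\tfrac12zq'=p,\qquad p'=-(1+\kappa).$$
These are Hermitian metrics of Bianchi class VIII for $\kappa<0$, and of class II for $\kappa=0$.

In an orthonormal frame, the curvature $R^g$ of $g=\rho^{-2}\bar g$ is a continuous function of the $2$-jet of $(\bar g,\rho)$, including at $\rho=0$. Hence there is a constant $\La$ which bounds $|R^g|$ for all the solutions (\ref{hyp}) and (\ref{herm}).

\section{Deformation of approximate solutions}

In this section distances and norms refer to $\bar g$. H\"older norms are defined by covariant derivatives and parallel transport along short paths, so that they are unchanged by passing to a covering.

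Consider a sequence of pairs $(\bar g_j,\rho_j)$ on compact manifolds $M_j$. We say that it has {\it bounded geometry} on given subsets if, around each of their points, a ball of fixed radius lies in a coordinate ball or half-ball in which $\bar g_j$, its inverse and $\rho_j$ are bounded in every $C^k$, independently of $j$. We call the sequence {\it uniform} if there is a constant $R$ such that:

\begin{enumerate}
\item[(a)] every point of $M_j$ is within distance $R$ of $\partial M_j$;
\smallskip

\item[(b)] there are functions $\chi_j:M_j\to[0,1]$, bounded in every $C^k$, with the following property. For each of the supports of $\chi_j$ and $1-\chi_j$, the $(R+4)$-neighbourhood has a finite covering on which the geometry is bounded over the $(R+3)$-neighbourhood.
\end{enumerate}

The coverings in (b) are only needed in Section 4, where short closed geodesics occur.

The sequence is an {\it approximate solution} if $\Om(0)-\om$ and $S(0)$ tend to zero in every $C^k$. By Lemma \ref{equation} (i), a uniform sequence has this property when all its local limits, taken in the above charts, are solutions.

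\begin{theo}\label{deform}
Let $(M_j,\bar g_j,\rho_j)$ be a uniform approximate solution and let $k\ge2$. For large $j$ there is a smooth metric $\bar g'_j$ on $M_j$ such that $(\bar g'_j,\rho_j)$ is a solution, and $\|\bar g'_j-\bar g_j\|_{C^k}\to0$.
\end{theo}

Fix $\mu\in(0,1)$ and write $\|\cdot\|_k$ for the $C^{k,\mu}$ norm. We first prove a uniform Runge-type property, by the duality argument of Lax and Malgrange.

\begin{Lemma}\label{runge}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$, independent of $j$, with the following property. For every section $h$ of $S^2_0E$ over $M_j$ of class $C^{k+1,\mu}$, there is a smooth $E$-valued $1$-form $b$ with
$$\|Lb-h\|_k\le\varepsilon\|h\|_{k+1},\qquad \|b\|_{k+1}\le C_\varepsilon\|h\|_{k+1}.$$
For fixed $j$ and $\varepsilon$, the forms $b$ can all be taken in one finite-dimensional space.
\end{Lemma}

\begin{proof}
Suppose first that $h$ is supported in a unit ball $B(x,1)$, and that the geometry is bounded on $B(x,R+3)$. We claim that $b$ can be found with compact support in $B(x,R+2)$. Such a support is allowed to meet the boundary.

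If the claim fails, there is a sequence of such balls and sections $h_n$, with $\|h_n\|_{k+1}=1$, for which no $b$ of norm at most $n$ will do. Pass to a subsequence along which the pairs converge smoothly and $h_n$ converges to some $h$ in $C^{k+1}$. The limit $U$ of the balls of radius $R+2$ is connected, and has non-empty boundary by (a). It suffices to show that $h$ is a $C^{k+1}$-limit of sections $Lb$, with $b$ smooth and compactly supported in $U$; one such $b$ then serves for all large $n$.

Let $\psi$ be a $C^{k+1}$-continuous linear form on compactly supported sections over $U$ which vanishes on all $Lb$. Attach an exterior collar to $\partial U$, obtaining a connected manifold $U^+$ without boundary, and extend $\bar g$ and $B$ smoothly. Then $\psi$ is a distribution on $U^+$, supported in $U$, with $L^*\psi=0$. The operator $LL^*$ has the scalar principal symbol of a Laplacian. Hence $\psi$ is smooth, and by Aronszajn's unique continuation theorem \cite{Ar} it vanishes, since it vanishes on the collar. The Hahn--Banach theorem proves the claim.

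In general, write $h=\chi_jh+(1-\chi_j)h$ and lift each term to the covering given by (b). Decompose the lift by a partition of unity with bounded derivatives, subordinate to unit balls with uniformly separated centres. The concentric balls of radius $R+2$ have bounded overlap. We can thus apply the claim to each piece, with a smaller $\varepsilon$, and add the results. Averaging over the sheets of the covering gives a form on $M_j$ with the same bounds, because $L$ commutes with this averaging.

Finally, on a fixed $M_j$ the unit sphere of $C^{k+1,\mu}$ is precompact in $C^{k,\mu}$. Apply the above, with $\varepsilon/2$, to the elements of a finite $\varepsilon/2$-net, and take the span of the resulting forms.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{deform}.}
All constants below are independent of $j$. The operator $DD^*$ differs from a positive multiple of $\nabla^*\nabla$ by a first order operator with bounded coefficients. For a large fixed $\lambda$, the maximum principle applied to $|u|^2$ gives
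$$\sup|u|\le C\sup|(DD^*+\lambda)u|\qquad\text{if } u|_{\partial M_j}=0.$$
By the Schauder estimates in the charts of (b), the Dirichlet problem $(DD^*+\lambda)u=f$ therefore has a unique solution, and $\|u\|_{k+2}\le C\|f\|_k$. We have
$$LD^*u=f-h,\qquad h=\lambda u-BD^*u,\qquad \|h\|_{k+1}\le C_1\|f\|_k.$$
Let $b$ be given by Lemma \ref{runge}, with $\varepsilon=1/(4C_1)$. The form $a[f]=D^*u+b$ satisfies
\begin{equation}\label{almost}
\|La[f]-f\|_k\le\tfrac14\|f\|_k,\qquad \|a[f]\|_{k+1}\le C_2\|f\|_k.
\end{equation}

Put $\delta=\|\Om(0)-\om\|_k+\|S(0)\|_k$. By (\ref{S}) and Lemma \ref{equation} (iii), for $a,a'$ of norm at most one,
\begin{equation}\label{nonlinear}
\|S(a+a')-S(a)-La'\|_k\le C_3\big(\delta+\|a\|_{k+1}+\|a'\|_{k+1}\big)\|a'\|_{k+1}.
\end{equation}
Define $a_0=0$ and $a_{n+1}=a_n+a[-S(a_n)]$. For $\delta$ small, (\ref{almost}) and (\ref{nonlinear}) give by induction
$$\|S(a_n)\|_k\le2^{-n}\delta,\qquad \|a_n\|_{k+1}\le2C_2\delta.$$
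The limit $a$ satisfies $S(a)=0$.

Summing the two parts of the corrections separately, we get $a=D^*u+b$. Here $u\in C^{k+2,\mu}$ vanishes on the boundary, and $b$ lies in a finite-dimensional space of smooth forms. The equation $S(D^*u+b)=0$ is a second order system for $u$, with smooth coefficients. The symbol of its linearization is close to that of $DD^*$, so it is strongly elliptic. By regularity for the Dirichlet problem \cite{ADN}, $u$ is smooth up to the boundary, and so is $a$. Since $\|\Om(a)-\om\|_k\le C\delta$, Lemma \ref{equation} (ii) concludes the proof. \qed

\section{Attaching thickened arcs and surfaces}

\subsection{The general scheme}\label{scheme}

Let $g=\rho^{-2}\bar g$ be a conformally compact solution on $M$. Fix a compact set $C\subset\Int M$, an integer $k\ge2$ and $\varepsilon>0$. A compact smooth manifold $M'\supset M$ will be called an {\it allowed extension} of $M$ if it carries a conformally compact solution $g'$ such that
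\begin{equation}\label{allowed}
\|g'-g\|_{C^k(C)}<\varepsilon,\qquad \sup|R^{g'}|<\max(\sup|R^g|,\La)+\varepsilon.
\end{equation}
The propositions below hold for every choice of $(C,k,\varepsilon)$, but the manifold $M'$ may depend on this choice. By using $\varepsilon/2,\varepsilon/4,\dots$ in turn, we may apply them any finite number of times in succession.

Let $Z\subset\partial M$ be a closed submanifold of dimension $d\le2$, with trivialized normal bundle in $\partial M$, and let $g_Z$ be the metric induced by $\bar g$. Since $|\dd\rho|=1$ on $\partial M$, we can identify a neighbourhood of $Z$ with a neighbourhood of $Z\times\{0\}$ in $Z\times\R^{3-d}\times[0,\infty)$ in such a way that, in the coordinates $(x,y)$ of the last two factors,
$$\rho=y,\qquad \bar g=g_Z+|\dd x|^2+\dd y^2\ \text{ at the points of } Z.$$
Extend $r=(|x|^2+y^2)^{1/2}$ to a smooth positive function on $M\setminus Z$ and put $\sigma=-\log r$. The pair $(r^{-2}\bar g,r^{-1}\rho)$ on $M\setminus Z$ defines the same metric $g$. As $\sigma\to\infty$ it agrees with
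\begin{equation}\label{end}
\big(\dd\sigma^2+e^{2\sigma}g_Z+g_{S^{3-d}_+},\ z\big)
\end{equation}
up to terms which are $O(e^{-\sigma})$ with all their derivatives. In particular it has bounded geometry, all points are at a bounded distance from the boundary, and its local limits at infinity are (\ref{hyp}).

For a large integer $j$, use a cut-off function to make the pair equal to (\ref{end}) for $\sigma\ge j$, and discard the region $\sigma>j+1$. Let $N$ be a compact $(d+1)$-manifold with $\partial N=Z$. Suppose that a $D^{3-d}$-bundle over $N$ carries a pair which is equal to (\ref{end}) over a collar $[j,j+1]\times Z$ of $\partial N$. Gluing, we obtain a pair on a compact manifold $M_j$. This manifold is $M$ with the disc bundle attached along $Z\times D^{3-d}$.

{\it If this sequence of pairs is uniform, and if its local limits over $N$ are among the solutions of Section \ref{models}, then $M_j$ is an allowed extension for large $j$.} This follows from Theorem \ref{deform} and the last paragraph of Section \ref{models}.

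\begin{prop}\label{one}
Attaching an oriented $1$-handle is an allowed extension.
\end{prop}

\begin{proof}
Let $Z$ consist of two points, let $N$ be an interval, and use the product pair on $N\times S^3_+$.
\end{proof}

\subsection{Surfaces}

\begin{prop}\label{surface}
Let $\gamma$ be a knot in $\partial M$.

{\rm (i)} For some framing of $\gamma$, attaching a $2$-handle along $\gamma$ is an allowed extension.

{\rm (ii)} For every framing of $\gamma$, there is a compact connected oriented surface $\Sigma$, with one boundary component, such that attaching $\Sigma\times D^2$ along $\partial\Sigma\times D^2$ with this framing is an allowed extension.
\end{prop}

\begin{proof}
Take $Z=\gamma$, and scale $\bar g$ so that $g_Z=\dd t^2$ with $t\in\R/2\pi\Z$. Choose an odd, non-increasing smooth function $w_0$, equal to $-1$ on $[\frac12,\infty)$. On the cylinder $[j,3j]\times\gamma$ put
$$w(\sigma)=w_0\Big(\frac\sigma j-2\Big),\qquad f(\sigma)=\exp\Big(j+\int_j^\sigma w\Big),$$
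$$g_\Sigma=\dd\sigma^2+f^2\dd t^2,\qquad \kappa=-w^2.$$
Then $f\ge e^j$, $f=e^\sigma$ near $\sigma=j$, and $f=e^{4j-\sigma}$ near $\sigma=3j$. The Gauss curvature is $\kappa-w'$.

We close the end $\sigma=3j$ with a hyperbolic surface $\Sigma_0$. For (i), $\Sigma_0$ is the hyperbolic plane, with metric $\dd\tau^2+\sinh^2\!\tau\,\dd t^2$. For (ii), $\Sigma_0$ is a surface of large genus, glued from pairs of pants with all cuffs of length $2\pi$, together with one funnel $\dd\tau^2+\cosh^2\!\tau\,\dd t^2$. Its injectivity radius is bounded below independently of the genus. In both cases we change the warping function to $e^\tau/2$ for $\tau\ge j$, interpolating on $[j-1,j]$. We then cut at $\tau=j+\log2$ and glue to the cylinder. Let $\Sigma$ be the resulting surface, and extend $\kappa$ by $-1$.

The metrics $g_\Sigma$ have bounded geometry. Both $\dd\kappa$ and the difference between $\kappa$ and the Gauss curvature tend to zero in every $C^l$ as $j\to\infty$.

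Let $\eta$ be a cut-off function on $\Sigma$ which vanishes for $\sigma\le j+1$ and equals $1$ for $\sigma\ge j+2$ and on $\Sigma_0$. Consider the $2$-form
$$\Phi=\big(\pm(1+\kappa)+c\,\eta\big)\,v_\Sigma,$$
where the sign is the one which makes (\ref{herm}) self-dual for the orientation induced by $M$. In case (i) the area of $\Sigma$ tends to infinity, so we can choose constants $c\to0$ with $\int\Phi\in2\pi\Z$. In case (ii) the integral of $(1+\kappa)v_\Sigma$ depends only on $j$. For each $j$ we take the genus so large that $\int\Phi=0$ for some $c$ with $|c|\le1/j$.

Then $\Phi$ is the curvature of a connection $\dd\varphi+\alpha$ on a plane bundle over $\Sigma$, trivialized over the collar $[j,j+1]\times\gamma$, with $\alpha=0$ there. In case (ii) the relative Euler number is zero, so the trivialization extends over $\Sigma$.

Define a pair on the disc bundle by (\ref{herm}), with $\kappa$ now a function. It equals (\ref{end}) over the collar. The glued pairs have bounded geometry and satisfy (a). In any local limit over $\Sigma$, the function $\kappa$ is constant, the Gauss curvature is $\kappa$, and $\dd\alpha=\pm(1+\kappa)v_\Sigma$. Section \ref{scheme} thus applies.
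\end{proof}

\subsection{A substitute for a $2$-handle}

We shall use three results of Freedman and Quinn \cite[Sec.~8.2, 9.3, 11.7]{FQ}.

\begin{enumerate}
\item[(T1)] A topological $4$-manifold without compact components has a smooth structure, which can be chosen to extend a given one on its boundary.
\smallskip

\item[(T2)] A knot in $S^3$ of Alexander polynomial one bounds a locally flat disc in the $4$-ball, whose complement has fundamental group $\Z$.
\smallskip

\item[(T3)] Locally flat surfaces have normal bundles, unique up to isotopy. A locally flat $2$-sphere in $S^4$ whose complement has fundamental group $\Z$ is topologically unknotted.
\end{enumerate}

For a $2$-handle $h=D^2\times D^2$, we call $S^1\times D^2$ the attaching region and $D^2\times S^1$ the free boundary.

\begin{prop}\label{fake}
Let a $2$-handle $h$ be attached to $M$ along any framed knot. There is a locally flat $4$-ball $\beta\subset h$, meeting $\partial h$ in the attaching region, and a smooth structure on $\beta$, such that $M\cup\beta$ is an allowed extension. Moreover:

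{\rm (i)} the closure $Y$ of $h\setminus\beta$ is connected, and the inclusion of the free boundary of $h$ in $Y$ induces an isomorphism of fundamental groups;

{\rm (ii)} $\beta$ contains a topological $2$-handle $h'$ with the same attaching region, such that $h$ is obtained from $h'$ by adding a collar, pinched at the corner, to its free boundary.
\end{prop}

\begin{proof}
Let $\Sigma$ be a surface as in Proposition \ref{surface} (ii), viewed as a disc with bands, and let $a_i,b_i$ be the standard curves, each running once over one band. Choose distinct points $\theta_1,\theta_2\in S^1$. We identify $a_i$ with $a_i\times\{\theta_1\}$ and $b_i$ with $b_i\times\{\theta_2\}$; these are disjoint knots in $\Sigma\times S^1$.

The manifold $\Sigma\times D^2$ is a $4$-ball with $1$-handles, one for each band. If $2$-handles are attached along all the $a_i$ and $b_i$, they cancel these $1$-handles, whatever the framings, and even if local knots are tied in the curves. The result is a smooth $4$-ball, with the knot $\partial\Sigma\times\{0\}$ in its boundary. The product framing of this knot is its Seifert framing, since $\Sigma\times\{\theta\}$ is a Seifert surface for $\theta\ne\theta_1,\theta_2$.

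By Proposition \ref{surface} (ii) and then (i), we can therefore attach along any framed knot, as an allowed extension, a $4$-ball glued by a tubular neighbourhood of {\it some} knot in $S^3$ with its Seifert framing. Call such a piece a {\it knotted handle}. Attaching it amounts to tying a local knot in the attaching circle and then attaching an ordinary $2$-handle.

Now attach $\Sigma\times D^2$ along the given framed knot. Attach ordinary $2$-handles along the $b_i$, with any allowed framings. Attach knotted handles along the $a_i$, with the framing defined by the surface $\Sigma\times\{\theta_1\}$. The union $\beta$ of these pieces is a smooth $4$-ball, glued to $M$ along a neighbourhood of a knot $\mathcal K\subset\partial\beta$, and $M\cup\beta$ is an allowed extension.

We claim that $\mathcal K$ has Alexander polynomial one. If the knotted handles were replaced by ordinary ones with the same framings, the surface $\Sigma\times\{\theta_1\}$ would compress to a disc, and $\mathcal K$ would be trivial. The actual exterior of $\mathcal K$ differs from the exterior of this trivial knot by the replacement of solid tori with knot exteriors. Each of these knot exteriors maps to the corresponding solid torus by a homology equivalence which is the identity on the boundary. These pieces lift to the infinite cyclic cover, because $a_i$ and its meridian have degree zero over the $S^1$ factor. The homology of the infinite cyclic cover is thus that of a trivial knot, which proves the claim.

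By (T2), $\mathcal K$ bounds a locally flat disc $\Delta\subset\beta$ with $\pi_1(\beta\setminus\Delta)=\Z$. Let $h'=\Delta\times D^2$ be a tubular neighbourhood extending the attaching region. Form the double $S^4=\beta\cup\bar\beta$, with the mirror images $\bar\Delta$ and $\bar h'$ in $\bar\beta$. By van Kampen's theorem and (T3), the sphere $\Delta\cup\bar\Delta$ is unknotted, so that
$$S^4\setminus\Int\bar h'=h'\cup(D^3\times S^1),\qquad \partial D^3=\Delta\cup\bar\Delta.$$
The right-hand side is $h'$ with a pinched collar added to its free boundary $\Delta\times S^1$. It is therefore a $2$-handle with the same framed attaching region, and we identify it with $h$. Then $h'\subset\beta\subset h$, which proves (ii). Finally, $Y$ is the exterior of $\bar\Delta$ in $\bar\beta$, and the free boundary of $h$ is $\bar\Delta\times S^1$. This proves (i).
\end{proof}

\section{Attaching thickened $3$-manifolds}

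Let $H$ be a handlebody of genus at least two, with boundary $T$. In this section we prove the following.

\begin{prop}\label{page}
Let $H\times[-1,1]$ be attached to $M$ along $T\times[-1,1]$. There is a connected smooth hypersurface $N\subset H\times(-1,1)$, with $\partial N=T\times\{0\}$, which separates $H\times\{-1\}$ from $H\times\{1\}$, and such that attaching to $M$ a tubular neighbourhood of $N$ is an allowed extension.
\end{prop}

A link in the interior of $H$ is called {\it slice} if it bounds disjoint smooth discs in $H\times[0,1)$, lying over $\Int H$. The discs define longitudes $\ell$. If $m$ denotes a meridian, {\it $1/n$ surgery} is the Dehn filling along $m+n\ell$. The next lemma is a form of a well-known argument, compare \cite{Gor}.

\begin{Lemma}\label{embed}
Let $N$ be obtained from $H$ by a $1/n$ surgery on each component of a slice link, all the integers $n$ being even. Then $N$ embeds in $H\times(-1,1)$ as a hypersurface with boundary $T\times\{0\}$, separating $H\times\{-1\}$ from $H\times\{1\}$.
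\end{Lemma}

\begin{proof}
Double the discs across $H\times\{0\}$. This gives disjoint spheres, each with a neighbourhood $S^2\times D^2$ meeting $H\times\{0\}$ in $S^1\times D^2$, where $S^1$ is the equator. Let $R_\theta$ be the rotation of angle $\theta$ about the polar axis. As $n$ is even, the loop $R_{n\theta}$ is contractible in ${\rm SO}(3)$. Choose a smooth map $\mathcal R:D^2\to{\rm SO}(3)$ which equals $R_{n\theta}$ near the boundary, $\theta$ being the polar angle. Replace $S^1\times D^2$ by
$$\{(\mathcal R(\zeta)x,\zeta):\ x\in S^1,\ \zeta\in D^2\}.$$
This solid torus agrees with the old one near its boundary, and its meridian is $m+n\ell$. It still divides $S^2\times D^2$ into two parts, which meet the boundary in the same two pieces as before.
\end{proof}

\subsection{Hyperbolic manifolds with wide collars}

Write $H=S\times[-1,1]$, with corners rounded, where $S$ is a disc with holes. Let $\iota$ be the reflection in $S\times\{0\}$. Fix a collar $T\times[0,1]$ of $T=T\times\{0\}$ in $H$, on which $\iota$ acts through the first factor.

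We use Thurston's Dehn filling theorem \cite{Th} in the following form. Consider a hyperbolic $3$-manifold of finite volume with compact geodesic boundary. If the filling slopes avoid a finite set on each cusp, the filled manifold is hyperbolic with geodesic boundary. As all the slopes tend to infinity, these metrics converge smoothly to the original one on compact sets. (The statement with boundary follows from the usual one by doubling.)

\begin{Lemma}\label{wall}
There is a $C^\infty$-compact set $\mathcal C$ of metrics on $T$ with the following property. For every $w>0$ there is a link $\mathcal L\subset T\times(0,1)$, slice in $H$, such that for all large $n$ the manifold $Q$ obtained from $T\times[0,1]$ by $1/n$ surgery on each component of $\mathcal L$ is hyperbolic with geodesic boundary. The two boundary components have disjoint collars of width $w$, and their metrics belong to $\mathcal C$ up to isotopy.
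\end{Lemma}

\begin{proof}
{\it Circle packings.} Write $T=T_+\cup\iota(T_+)$, where $T_+$ is the part of $T$ on one side of $S\times\{0\}$. Choose an $\iota$-invariant triangulation of $T$ for which $T_+$ is a union of {\it quadrilaterals}, each made of two triangles with a common edge, its diagonal. Subdivide each triangle regularly into $\nu^2$ triangles. These are again grouped into quadrilaterals, and the valences are bounded independently of $\nu$.

By the Koebe--Andreev--Thurston theorem \cite[Ch.~13]{Th}, there is a hyperbolic metric $h_\nu$ on $T$ which carries a circle packing with this triangulation as its nerve. As in \cite{BS}, the $h_\nu$ stay in a compact part of Teichm\"uller space, and the radii tend uniformly to zero. Let us recall the reason. The radii are bounded above, since the area is fixed. Tangent circles have comparable radii, by the ring lemma \cite{RS}. Hence the natural maps from the surface made of equilateral triangles to $(T,h_\nu)$ are uniformly quasiconformal. The conformal structure of their source does not depend on $\nu$. This bounds the $h_\nu$ in Teichm\"uller space, and shows that the maps are equicontinuous. The radii therefore tend to zero.

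\smallskip

{\it Augmented links.} Consider $T\times[0,\infty)$ with the metric $\dd\tau^2+\cosh^2\!\tau\,h_\nu$. The circles of the packing, and the dual circles through the three points of tangency in each triangle, are circles at infinity. Remove the open half-spaces which they bound. What remains is a manifold with corners $\Pi$, of finite volume, with geodesic boundary $T\times\{0\}$. Its other faces meet at right angles. There is a white ideal polygon for each circle of the packing, and a black ideal triangle for each triangle. Since the radii tend to zero, $\Pi$ contains $T\times[0,w+1]$ for large $\nu$.

Take two copies of $\Pi$ and identify corresponding white faces. The two black triangles of a quadrilateral have an ideal vertex in common. Glue them by an isometry fixing this vertex, either within each copy of $\Pi$, or crosswise between the two copies. The choice can be made freely for each quadrilateral.

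This is the Agol--Thurston decomposition of a fully augmented link complement, see \cite[Appendix]{La}, \cite{Pu}, and \cite{FPS} for general surfaces. The result is a hyperbolic manifold of finite volume with geodesic boundary. It is complete, because all the gluings preserve the canonical horocycles of the black triangles. It is the complement in $T\times[0,1]$ of the following link, drawn on $T\times\{\frac12\}$. In each quadrilateral there are two strands which join the midpoints of the four sides and pass across the diagonal, and a small unknotted {\it crossing circle} around these two strands. The strands are parallel for the first gluing and have one crossing for the second.

\smallskip

{\it Choice of the link.} Over $T_+$ the strands form arcs, with ends over $\partial T_+$, and closed curves. If there is a closed curve, then, as $T_+$ is connected, it shares a quadrilateral with some other component. Changing the choice at this quadrilateral merges the two. After finitely many changes only arcs remain. We extend the diagram to $T$ by reflection.

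Fill the crossing circles over $T_+$ with slope $1/n_0$, and their mirror images with slope $-1/n_0$, where $n_0$ is large. This leaves $T\times[0,1]$ unchanged and inserts full twists in the strands. The strands now form an $\iota$-invariant link $\mathcal L$, which is the double of a system of disjoint arcs in $S\times[0,1]$ with ends on $S\times\{0\}$. We may assume that the arcs meet $S\times\{0\}$ orthogonally. Rotating them, by
\begin{equation}\label{spin}
(x,s)\longmapsto(x,s\cos\theta,s\sin\theta)\in H\times[0,1),\qquad 0\le\theta\le\pi,
\end{equation}
gives disjoint discs bounded by $\mathcal L$. Thus $\mathcal L$ is slice.

For fixed $n_0$, the $1/n$ slopes on $\mathcal L$ tend to infinity with $n$. If $n_0$ and then $n$ are large, the Dehn filling theorem shows that $Q$ is hyperbolic, that its collars have width at least $w$, and that its boundary metrics are as close to $h_\nu$ as we wish.
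\end{proof}

\subsection{Proof of Proposition \ref{page}}

Let $H'$ be the closure of $H\setminus(T\times[0,1])$. By a theorem of Myers \cite{My}, every link in a compact oriented $3$-manifold without spherical boundary components is concordant to a link whose exterior is simple. By Thurston's theorem such an exterior is hyperbolic, with geodesic boundary apart from the tori. Applied to a trivial knot, this gives a slice knot $J\subset H'$ with hyperbolic exterior. A $1/n$ surgery on $J$, with $n$ large and even, yields a compact hyperbolic manifold $Q_0$ with geodesic boundary $T\times\{1\}$. We fix it once and for all.

For a large integer $j$, let $Q$ be given by Lemma \ref{wall}, with $w=3j$ and $n$ even, and put $N=Q\cup Q_0$. For small $\delta$, the discs (\ref{spin}) do not meet $H'\times[0,\delta]$, whereas $J$ bounds a disc inside this set. Hence $\mathcal L\cup J$ is slice, and $N$ embeds as required by Lemma \ref{embed}.

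It remains to put a metric on $N$. Take $Z=T$ in Section \ref{scheme}. The two collars of $Q$ have metrics
$$\dd\tau^2+\cosh^2\!\tau\,h^i,\qquad 0\le\tau\le3j,\qquad h^0,h^1\in\mathcal C.$$

In the collar of $T\times\{0\}$, discard the region $\tau<j$, and use the metric $\dd\tau^2+e^{2\tau}h(\tau)$. Here $h(\tau)$ is a convex combination of $g_Z$ and $e^{-2\tau}\cosh^2\!\tau\,h^0$, equal to the former for $\tau\le j+1$ and to the latter for $\tau\ge2j$.

In the collar of $T\times\{1\}$, replace $h^1$ by a convex combination of $h^1$ and the boundary metric of $Q_0$, equal to the latter for $\tau\le j$ and to $h^1$ for $\tau\ge2j$. We can then glue $Q_0$ smoothly along $\tau=0$.

In both cases we choose the coefficients of the convex combination with all $\tau$-derivatives $O(1/j)$. Every metric on $T$ which occurs lies in a fixed compact set, and in the modified regions it is multiplied by a factor of order at least $e^{2j}$. The local limits in these regions are therefore of the form $\dd\tau^2+e^{2\tau}(\text{flat})$. Thus all local limits of $N$ are hyperbolic.

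Give $N\times S^1_+$ the product metric and $\rho=z$. This pair equals (\ref{end}) near $\partial N$, with $\sigma=\tau$, and its local limits are (\ref{hyp}). The glued pairs satisfy (a).

To check (b), let $\chi_j$ decrease from $1$ to $0$ over the interval $\frac52j\le\tau\le\frac52j+1$ in each collar. Let it be $0$ on the part of $Q$ between these intervals, and $1$ everywhere else. The geometry is bounded on any fixed neighbourhood of the support of $\chi_j$. For large $j$, any fixed neighbourhood of the support of $1-\chi_j$ lies over the unmodified part of $Q$. The group $\pi_1(Q)$ is finitely generated and linear, hence residually finite. So $Q$ has a finite covering without closed geodesics of length less than one, and this covering has bounded geometry.

The sequence is thus uniform, and Section \ref{scheme} applies. \qed

\section{Open $4$-manifolds}

Let $X$ be a connected, non-compact, oriented topological $4$-manifold without boundary. By a {\it domain} we mean a compact connected locally flat $4$-dimensional submanifold $M\subset X$ such that $X\setminus\Int M$ has no compact component. An {\it Einstein domain} is a domain endowed with a smooth structure and a conformally compact solution, self-dual for the orientation of $X$.

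\begin{theo}\label{engulf}
Let $(M,g)$ be an Einstein domain. Let $C\subset\Int M$ and $K\subset X$ be compact, let $k\ge2$ and $\varepsilon>0$. There is an Einstein domain $(M',g')$ whose interior contains $C\cup K$, whose smooth structure agrees with that of $M$ near $C$, and which satisfies {\rm (\ref{allowed})}.
\end{theo}

\begin{proof}
We may enlarge $C$ so that it contains a neighbourhood of the original set.

\smallskip

{\it Step 1: handles of index one and two.} By (T1), the smooth structure of $M$ extends to $X$. Choose a smooth domain $X_1$ whose interior contains $M\cup K$. Every component of $X_1\setminus\Int M$ meets both $\partial M$ and $\partial X_1$. Hence $X_1$ is obtained from $M$ by attaching handles of index $1$, $2$ and $3$, in this order, and a collar.

Let $V$ be the union of $M$, the $1$-handles and the $2$-handles $h_i$. Let $B_l$ be the cores of the $3$-handles. Turning the decomposition upside down, we see that
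\begin{equation}\label{retract}
(X_1\setminus\Int V)\setminus\textstyle\bigcup_lB_l\quad\text{deformation retracts onto } \partial X_1.
\end{equation}
We may assume that the spheres $\partial B_l$ meet the free boundary of each $h_i$ in finitely many discs $D^2\times\{\theta\}$.

Attach the $1$-handles by Proposition \ref{one}, and replace each $h_i$ by a ball $\beta_i$ as in Proposition \ref{fake}. We obtain an Einstein domain $M_1\subset V$, and
$$U:=X_1\setminus\Int M_1=(X_1\setminus\Int V)\cup\textstyle\bigcup_iY_i,$$
where $Y_i$ is the closure of $h_i\setminus\beta_i$.

\smallskip

{\it Step 2: cutting the complement.} By Proposition \ref{fake} (i), the projection $D^2\times S^1\to S^1$ of the free boundary extends to a map $Y_i\to S^1$. We take this map constant near some interior point. By (T1), the complement of this point has a smooth structure compatible with the boundary, and we may take the map smooth.

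Choose a regular value $\theta_0$, different from the constant, and let $F_i$ be the component of its preimage which contains $D^2\times\{\theta_0\}$. This two-sided hypersurface meets the generator $\{0\}\times S^1$ of $\pi_1(Y_i)=\Z$ exactly once. Consequently $Y_i\setminus F_i$ is connected, and every loop in it is contractible in $Y_i$.

After an isotopy of $S^1$, all the discs in which the $\partial B_l$ meet $\partial h_i$ are close to $D^2\times\{\theta_0\}$. Extend each of them into $Y_i$ by a parallel copy of $F_i$. The cores $B_l$ thereby extend to disjoint, connected, two-sided hypersurfaces $P_l\subset U$, with non-empty boundary contained in $\partial M_1$. Put $P=\bigcup_lP_l$.

Each component of $Y_i\setminus P$ meets the free boundary of $h_i$ in a single sector $D^2\times(\text{arc})$, or in the whole free boundary if $P$ misses $Y_i$. A path in this component with ends in the sector is homotopic in $Y_i$, with fixed ends, to a path in the sector. Together with (\ref{retract}), this gives the following property of $P$:

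\begin{enumerate}
\item[($*$)] every component of its complement in $U$ meets $\partial X_1$, and every path in this complement with ends on $\partial X_1$ is homotopic in $U$, with fixed ends, to a path in $\partial X_1$.
\end{enumerate}

\smallskip

{\it Step 3: hypersurfaces.} Choose disjoint product neighbourhoods $P_l\times[-1,1]$. Removing from $P_l$ tubular neighbourhoods of finitely many proper arcs turns it into a handlebody $H_l$ of genus at least two. The products of these tubular neighbourhoods with $[-1,1]$ are $1$-handles, which we attach to $M_1$ by Proposition \ref{one}. Then we apply Proposition \ref{page} to each $H_l\times[-1,1]$. Let $M_2$ be the result.

The complement of $M_2$ in $P_l\times[-1,1]$ has two components, one adjacent to each of the faces $P_l\times\{\pm1\}$. A path avoiding $M_2$ therefore leaves $P_l\times[-1,1]$ by the face through which it entered, and can be pushed off $P_l$ along the factor $[-1,1]$. It follows that $M_2\cap U$ also has property ($*$). In particular $M_2$ is an Einstein domain.

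\smallskip

{\it Step 4: engulfing.} Extend the smooth structure of $M_2$ to $X$, by (T1). For this new structure, choose a smooth domain $X_2$ containing $X_1$ in its interior, and a handle decomposition of $X_2$ relative to $M_2$, as in Step 1. Let $V_2$ be the union of $M_2$ and the handles of index one and two. Let $\Gamma$ be the union of the cocores of the $3$-handles, extended across the collar. It consists of disjoint proper arcs in $X_2\setminus M_2$, and $\Int X_2\setminus\Gamma$ is $V_2$ with an open collar added.

By ($*$), the parts of these arcs which enter $X_1$ can be homotoped to $\partial X_1$, without meeting $M_1$. In a smooth $4$-manifold, homotopic systems of arcs are isotopic. As $K\subset\Int X_1$, there is thus a diffeomorphism $\phi$, isotopic to the identity and supported in $\Int X_2\setminus M_1$, such that $\phi(\Gamma)\cap K=\emptyset$. In other words, $\phi^{-1}(K)$ is a compact subset of $\Int X_2\setminus\Gamma$.

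Apply Propositions \ref{one} and \ref{fake} once more, to the handles of $V_2$. This gives an Einstein domain $M_3\subset V_2$. By Proposition \ref{fake} (ii), $M_3$ contains a submanifold $V_2'\supset M_2$ such that $\Int X_2\setminus\Gamma$ is again $V_2'$ with an open collar added. Pushing outwards along this collar gives an orientation-preserving homeomorphism $\psi$ of $X$, equal to the identity near $C$, with $\phi^{-1}(K)\subset\Int\psi(V_2')$.

Put $M'=\phi\psi(M_3)$, with the smooth structure and the metric transported from $M_3$. Its interior contains $C\cup K$. The manifold $M_3$ was obtained from $M$ by finitely many allowed extensions, and $\phi\psi$ is the identity near $C$. The remaining assertions follow.
\end{proof}

\begin{theo}\label{main}
Let $X$ be a connected, non-compact, oriented topological $4$-manifold without boundary. Then $X$ has a smooth structure and a complete Riemannian metric $g$ with
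$${\rm Ric}=-3g,\qquad W^-=0.$$
The curvature of $g$ is bounded by a constant which does not depend on $X$.
\end{theo}

\begin{proof}
Let $K_n$ be compact sets exhausting $X$. Let $M_1$ be a ball in a chart, with the hyperbolic metric $g_1$, and fix $o\in\Int M_1$.

Given an Einstein domain $(M_n,g_n)$, choose a compact set $C_n\subset\Int M_n$ whose interior contains $C_{n-1}$, $K_{n-1}$ and the closed $g_n$-ball of radius $n$ about $o$. (We take $C_0=K_0=\emptyset$.) Apply Theorem \ref{engulf} with $C=C_n$, $K=K_n$, $k=n+1$ and $\varepsilon=\varepsilon_n$, to obtain $(M_{n+1},g_{n+1})$.

The smooth structures agree on the increasing open sets $\Int C_n$, which cover $X$. They thus define a smooth structure on $X$. If the $\varepsilon_n$ decrease fast enough, the $g_n$ converge smoothly on compact sets to a metric $g$, with $g\ge\frac14g_n$ on $C_n$ for every $n$, and $|R^g|\le\La+1$. This metric is self-dual and Einstein, with $s=-12$. A path from $o$ which leaves $C_n$ has $g$-length at least $n/2$. Hence $g$ is complete.
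\end{proof}

\begin{cor}
There are complete self-dual Einstein manifolds of negative scalar curvature which are homeomorphic, preserving orientation, to:

{\rm (i)} $Y\times\R$, for any connected oriented $3$-manifold $Y$ without boundary;

{\rm (ii)} the complement of a point in any closed connected oriented topological $4$-manifold.

\noindent
Every countable group is the fundamental group of a complete self-dual Einstein manifold, and every unimodular integral symmetric form is the intersection form of a simply connected one.
\end{cor}

\begin{proof}
(i) and (ii) are special cases of Theorem \ref{main}. A countable group is the fundamental group of an open oriented $4$-manifold built from $0$-, $1$- and $2$-handles. A unimodular form is realized by attaching $2$-handles to a ball and passing to the interior.
\end{proof}

\begin{rem}{\rm
(i) The induction can start from any Einstein domain, for instance from a Pedersen metric on the ball. The limit is then as close as we wish to this metric on a given compact set. In particular, for every $X$ the metric can be chosen not to be locally symmetric.

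(ii) The smooth structure is changed only because of Proposition \ref{fake}, which is needed since Proposition \ref{surface} (i) does not let us choose the framing. We do not know whether every {\it smooth} open oriented $4$-manifold carries a complete self-dual Einstein metric.

(iii) Condition (a) of Section 2 is essential to the argument. The method therefore says nothing about compact self-dual Einstein manifolds.}
\end{rem}

\end{document}
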